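# Thin quantum disks are Brownian trees

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that for every $\gamma\in(0,2)$, a $\gamma$-Liouville quantum gravity disk with positive cosmological constant and long boundary converges to the Brownian continuum random tree in the Gromov–Hausdorff–Prokhorov topology. Limits of this kind were known for pure gravity, $\gamma=\sqrt{8/3}$. We also show that the conformal structure degenerates to the same tree, and we compute its effective resistance per unit length exactly. The proof glues mated cells along a whole boundary arc of a Liouville surface. Read backwards, this operation removes a branch from a disk and leaves a disk of the same kind.

## 1 Introduction

A surface with a long boundary and little area must be thin. Random thin surfaces are expected to be branched polymers, whatever matter they carry. For pure gravity this is a theorem. Bettinelli [Bet15] showed that uniform quadrangulations with very large perimeter converge to Aldous' continuum random tree (CRT), and Baur, Miermont and Ray [BMR19] treated the corresponding limits of Brownian disks.

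These proofs read distances from a labelled tree, an encoding which is special to Liouville quantum gravity (LQG) with $\gamma=\sqrt{8/3}$. For other $\gamma$ the metric exists [DDDF20, GM21a], but it has no such description and even its dimension is unknown. As far as we know, the tree limit was open for every other $\gamma$, and the conformal structure of thin disks had not been determined for any $\gamma$. Related recent work concerns large deviations of the area of quantum disks [FT26] and a degeneration of the Schwarzian field theory [Los26].

We settle both questions for all $\gamma\in(0,2)$. Our tool is a conformal welding identity related to the mechanism that Ang [Ang23] used to derive the boundary BPZ equations of Liouville conformal field theory (LCFT).

### 1.1 Quantum disks with a cosmological constant

Fix $\gamma\in(0,2)$, let $d$ be the Hausdorff dimension of $\gamma$-LQG, and set
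$$Q=\frac\gamma2+\frac2\gamma,\qquad \theta=\frac{\pi\gamma^2}4,\qquad p=\frac4{\gamma^2},\qquad \mu=\sin\theta .$$
A quantum disk has an area measure $\mathcal A$ of total mass $A$, a boundary length measure $\mathcal L$, and a metric $D$. Let $\mathbb P_\ell$ be the law of the quantum disk with boundary length $\ell$, reweighted by $e^{-\mu A}$ and normalized to be a probability measure. Our choice of $\mu$ only fixes the unit of length.

Sample a root $o$ from $\mathcal L$ and embed the disk in $\mathbb H$ with $o=\infty$. Let $x(s)$, $s\in[0,\ell]$, be the counterclockwise parametrization of the boundary by quantum length, started from $o$.

### 1.2 Convergence to the Brownian tree

Let $\mathbf e$ be a standard Brownian excursion and $d_{\mathbf e}(s,t)=\mathbf e(s)+\mathbf e(t)-2\min_{[s,t]}\mathbf e$. The CRT $\mathcal T$ is the associated quotient of $[0,1]$. Its mass measure $\mathbf m$ is the image of Lebesgue measure.

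**Theorem 1.1.** *There is a constant $\mathfrak d\in(0,\infty)$ such that under $\mathbb P_\ell$, as $\ell\to\infty$,*
$$\big(\overline{\mathbb H},\ \ell^{-1/2}D,\ \mathcal A/A\big)\longrightarrow(\mathcal T,\ \mathfrak d\,d_{\mathbf e},\ \mathbf m)$$
*in law for the Gromov–Hausdorff–Prokhorov topology. Jointly, $\ell^{-1/2}D(x(\ell s),x(\ell t))\to\mathfrak d\,d_{\mathbf e}(s,t)$ uniformly in $s,t$.*

Write $\mathrm{Res}$ for the effective resistance, or extremal distance, between two boundary arcs. It depends only on the conformal structure.

**Theorem 1.2.** *Jointly with Theorem 1.1, for any finite collection of pairs $G_1,G_2$ of disjoint nondegenerate closed intervals in $(0,1)$,*
$$\ell^{-1/2}\,\mathrm{Res}\big(x(\ell G_1),x(\ell G_2)\big)\longrightarrow\frac{2\gamma^2}{4-\gamma^2}\,d_{\mathbf e}(G_1,G_2).$$

**Remark 1.3.** By scaling, the theorems also describe a disk of unit boundary length whose cosmological constant $\mu'$ tends to infinity. Its diameter has order $(\mu')^{1/4-1/d}$. Thus squeezing out the area shrinks the disk if $\gamma<\sqrt{8/3}$ and stretches it if $\gamma>\sqrt{8/3}$.

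**Corollary 1.4.** *Take a $\gamma$-quantum sphere with an independent $\mathrm{SLE}_{\gamma^2}$ loop. Weight it by $e^{-\mu A}$ and condition the loop to have quantum length $\ell$. As $\ell\to\infty$, the two sides of the loop, with their internal metrics, converge as in Theorems 1.1 and 1.2 to two independent CRTs.*

Indeed, by [AHS23b] the two sides are independent with law $\mathbb P_\ell$. Two independent CRTs mated along their contours encode $\mathrm{SLE}_8$ on the $\sqrt2$-quantum sphere [DMS21, MS19]. So the corollary is a continuum version, in the mating-of-trees sense, of the passage from dilute to dense polymers on random surfaces [DK88].

### 1.3 Pruning by conformal welding

In [Ang23], mated continuum random trees are glued to the boundary of an LCFT surface, and the result is again an LCFT surface. The area and boundary lengths change by a planar Brownian motion. For suitably coupled cosmological constants their exponential weight is a martingale [Ang23, Lemma 7.4].

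In cone coordinates these martingales are the plane wave solutions of $\Delta f=f$. The coupling then says that each boundary cosmological constant is the cosine of an angle. Thin disks correspond to the extreme value $-1$.

We glue two such cells along an entire arc, using the welding theorem of [AHS23a]. Each cell lowers the two endpoint singularities by $\gamma/2$, so two cells turn quantum typical points into points with no singularity. Both the old and the new surface are therefore ordinary quantum disks, marked in different ways.

Read backwards, this lets us cut off an arc of any length, at the price of a new boundary arc whose length has exponential tails. In the limit it becomes the branching property of the CRT. It also replaces the missing formulas for $D$, since two prunings place any local piece of the surface inside a disk of bounded size.

### 1.4 Outlook

We do not treat disks conditioned on the exact value of their area. In Corollary 1.4 we do not claim that the embedded loop converges to $\mathrm{SLE}_8$. Both statements seem likely to be true.

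**Organization of the paper.** Section 2 collects the inputs and bounds the diameter of a disk of bounded size. Section 3 proves the pruning identity, and Section 4 deduces tightness. Section 5 identifies the subsequential limits. Section 6 shows that $\mathfrak d$ is positive and does not depend on the subsequence.

## 2 Preliminaries

We use probabilistic language for $\sigma$-finite measures. Constants $C,c$ depend only on $\gamma$ and on their subscripts. The modified Bessel functions are $I_\nu$ and $K_\nu$.

### 2.1 Quantum disks

Let $\mathrm{QD}=\int\mathrm{QD}(\ell)\,d\ell$ be the infinite measure on quantum disks, with $|\mathrm{QD}(\ell)|\propto\ell^{-p-2}$. Let $\mathcal M_2(W)$ be the two-pointed disk of weight $W$, and $\mathcal M_2(W;a,b)$ its disintegration over the two boundary lengths. We use the following results.

**(Q1) Area** [AG21, ARS23]. For unit boundary length, $A$ is inverse gamma with shape $p$ and scale $1/(4\sin\theta)$. Hence $e^\ell\,\mathrm{QD}(\ell)[e^{-\mu A}]$ is a constant multiple of $\zeta(\ell)/\ell$, where
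$$\zeta(\ell)=\sqrt{2/\pi}\;\ell^{-1}e^\ell K_p(\ell).$$
The function $\zeta$ is decreasing, has order $\ell^{-p-1}$ near $0$, and satisfies $\zeta(\ell)\sim\ell^{-3/2}$ at infinity. Taking Laplace transforms also gives $A/\ell\to1/(2\mu)$ in $\mathbb P_\ell$-probability.

**(Q2) Typical points** [DMS21, Cer21, HRV18]. The measure $\mathcal M_2(2)$ is $\mathrm{QD}$ with two points sampled from $\mathcal L\otimes\mathcal L$.

Send three typical boundary points of the unit boundary length disk to fixed positions. Its field is then $h-\frac2\gamma\log L$, weighted by $L^{p-2}$. Here $h$ is a free boundary Gaussian free field plus $\gamma$-log singularities at the three points and a bounded function. The variable $L$ is the total boundary length of $h$, and it has moments of all real orders less than $p-1$.

**(Q3) Uniform embedding** [AHS24]. Embedding $\mathrm{QD}$ in $\mathbb H$ by a Haar-distributed Möbius map gives a multiple of the Liouville field with no insertions.

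For $W>\gamma^2/2$, embed $\mathcal M_2(W)$ in $(\mathbb H,0,\infty)$ and dilate by $e^T$, with $T$ sampled from Lebesgue measure. This gives a multiple of the Liouville field with log singularities of strength $Q+\gamma/2-W/\gamma$ at $0$ and $\infty$.

**(Q4) Welding** [AHS23a, Theorem 2.2], building on [She16]. For all $a,b>0$, cutting $\mathcal M_2(W_1+W_2;a,b)$ by an independent $\mathrm{SLE}_{\gamma^2}(W_1-2;W_2-2)$ gives
$$c_{W_1,W_2}\int_0^\infty\mathcal M_2(W_1;a,u)\times\mathcal M_2(W_2;u,b)\,du .$$

**(Q5) Mated cells** [AHS23a, Section 7.2], [ARS23]. Let $H(s,r)$ be the boundary Poisson kernel of the cone $\{0<\arg z<\theta\}$ between $s$ and $re^{i\theta}$, for standard Brownian motion killed at rate $1/2$. Without killing, the kernel is
$$H_0(s,r)=\frac{p^2}\pi\frac{(sr)^{p-1}}{(s^p+r^p)^2}.$$
There is one constant $C$ such that $\mathcal M_2(\gamma^2/2;s,r)[e^{-\mu A}]=CH(s,r)$ and $|\mathcal M_2(\gamma^2/2;s,r)|=CH_0(s,r)$.

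**(Q6) The metric** [GM21a, GM21b, HM22]. The metric $D$ is a length metric in the interior, locally determined by the field and conformally covariant. It extends continuously to a metric on the closed disk that induces the Euclidean topology. Multiplying boundary lengths by $\ell$ multiplies distances by $\ell^{2/d}$. Also $d<8$ [DG20].

### 2.2 Chords and the Brownian tree

A *chord* is an ordered pair $e=(x_1,x_2)$ of boundary points. The measure
$$\Lambda(de)=\frac{dx_1\,dx_2}{(x_1-x_2)^2}$$
is Möbius invariant. Through $x(\cdot)$ we also regard it as a random measure on pairs of times.

A *box* is a product $I\times J$ of disjoint arcs, and its *gaps* are the two complementary arcs. Every box is Möbius equivalent to some $[-e^T,-1]\times[1,e^T]$, which we call its *normal form*. From this,
$$\Lambda(I\times J)=2\log\cosh(T/2)=T+O(1),\qquad \pi\,\mathrm{Res}(\text{gaps})=T+O(1).\tag{2.1}$$
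Of a box and the box formed by its gaps, one has mass at most $\log2$.

A chord is *over* $x_0$ if $x_1<x_0<x_2$. Write $|e|=x_2-x_1$. On chords over $x_0$, the measure $\Lambda$ is the product of Lebesgue measure in $\log|e|$ and the uniform law for the relative position of $x_0$.

For a Brownian excursion of duration $\sigma$, define a measure on pairs of times by
$$\lambda=\int_0^\infty dy\sum\big(\delta_{(s,t)}+\delta_{(t,s)}\big),$$
where the sum is over the excursion intervals $(s,t)$ above level $y$. This is the length measure of the tree. View time modulo $\sigma$, and let $\lambda_{s,t}$ be the restriction of $\lambda$ to the arc from $s$ to $t$, shifted to start at $0$. Bismut's decomposition and re-rooting invariance [Ald93, AP98] give
$$\mathbf E_\sigma\!\int\lambda(ds,dt)f(s)F(\lambda_{s,t})=\frac1{\sqrt{8\pi}}\int_0^\sigma\! f(s)\,ds\int_0^\sigma\Big(\frac{\sigma}{v(\sigma-v)}\Big)^{3/2}\mathbf E_v[F(\lambda)]\,dv.\tag{2.2}$$

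### 2.3 A first bound on the diameter

**Lemma 2.1.** *There is $a>1$ such that $\mathbb E_\ell[\mathrm{diam}^8]\le C\ell^a$ for $\ell\le1$. For every $\varepsilon>0$, we have $\mathbb E_\ell[\mathrm{diam}^8]\le C_\varepsilon e^{\varepsilon\ell}$ for $\ell\ge1$.*

*Proof.* We first show that $\mathrm{diam}/A^{1/d}$ has all moments for the unweighted disk of unit boundary length. This ratio does not change when a constant is added to the field. By (Q2) and Hölder's inequality, we may therefore use the field $h$ on the unit disk.

Consider dyadic squares $S$ of side $2^{-k}$ with $5S$ inside the disk. Let $h_S$ be the circle average at this scale and $M_k=\max_Sh_S$. Let $D_S$ be the sum of the long-way crossing distances of the $2\times1$ rectangles in $3S$ formed by dyadic squares of side $2^{-k-1}$.

Chaining such crossings as in [DFGPS20, Section 3], and along Whitney squares near the boundary, gives
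$$\mathrm{diam}\le C\sum_k\max_SD_S .$$
By [DFGPS20, Proposition 3.1] and the negative moments of multiplicative chaos,
$$D_S\le X_S\min\big(A,\ (2^{-kQ}e^{h_S})^\gamma\big)^{1/d},\tag{2.3}$$
where the $X_S$ have uniformly bounded moments of every order.

We claim that $\mathbb E e^{tM_k}\le Ck^24^{kt}$ for $0<t\le\min(1,2-\gamma)$. First ignore the three singularities. There are $O(1/\delta)$ Whitney squares $W$ of side $\delta$, and $\mathbb Ee^{h_W}\le C/\delta$. Weighting by $e^{h_W}$ shifts $h_S-h_W$ by $O(1)$ for $S\subset W$. Under this weighting,
$$\mathbb E\max_{S\subset W}e^{h_S-h_W}\le\Big(\mathbb E\sum_{S\subset W}e^{2(h_S-h_W)}\Big)^{1/2}\le C(\delta2^k)^2 .$$
Summing over $W$ gives $\mathbb Ee^{M_k}\le Ck4^k$. By scaling, the half-annulus of radius $\delta$ around a singularity contributes at most $C\delta^{-t\gamma-t^2}(k\delta^24^k)^t$ to $\mathbb Ee^{tM_k}$. Summing over dyadic $\delta$ proves the claim.

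For any $\eta\in(0,1]$, (2.3) gives
$$A^{-1/d}\max_SD_S\le\big(\max_SX_S\big)\big(2^{-kQ}e^{M_k}A^{-1/\gamma}\big)^{\eta\gamma/d}.$$
Given $m$, take $\eta$ small. Since $Q>2$, the second factor decays exponentially in $k$ in $L^{2m}$. The first factor grows more slowly than any exponential in $L^{2m}$. Hence $\mathrm{diam}/A^{1/d}\in L^m$.

Now let $\ell\le1$, let $A_1$ be the area at unit boundary length, and take $a\in(1,\min(p,2))$. Scaling and Cauchy–Schwarz give
$$\mathbb E_\ell[\mathrm{diam}^8]\le C\,\mathbb E\big[(\ell^2A_1)^{16/d}e^{-2\mu\ell^2A_1}\big]^{1/2}\le C\,\mathbb E[(\ell^2A_1)^a]^{1/2}\le C\ell^a .$$
For $\ell\ge1$, (Q1) similarly gives $\mathbb E_\ell[\mathrm{diam}^m]\le C_me^\ell\ell^{C_m}$ for every $m$. Take $m$ large and apply Jensen's inequality. $\square$

## 3 The pruning identity

Given a chord $e=(x_1,x_2)$, call the counterclockwise arc from $x_1$ to $x_2$ the *cut arc*, and the other arc the *kept arc*. Let $\Gamma$ be an independent $\mathrm{SLE}_{\gamma^2}(0;\gamma^2-2)$ between $x_1$ and $x_2$, with the weight $\gamma^2-2$ on the side of the cut arc.

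The curve $\Gamma$ is simple and meets the boundary only at its endpoints. It divides the disk into a *remainder* $\mathcal R$, bounded by the kept arc, and a *cut piece* $\mathcal C$. We use the following support property [MW17, Section 2].

**(S)** Any compact set disjoint from the closed cut arc lies, with positive probability, in $\overline{\mathcal R}\setminus\Gamma$.

Let $r,v,u$ be the quantum lengths of the cut arc, the kept arc and $\Gamma$. Put $\rho=\min(r,v)$. The *Palm measure* is the joint law of the disk, a chord sampled from $\Lambda$, and $\Gamma$. Set
$$\mathfrak c=\frac{2\pi\gamma^2}{4-\gamma^2},\qquad\mathfrak a=\frac{\mathfrak c}{\sqrt{8\pi}} .$$

**Proposition 3.1.** *Under the Palm measure of $\mathbb P_\ell$, the time $s$ of $x_1$ and the lengths $(r,u)$ have joint density*
$$\pi_\ell(u,r)=w(u,r)\,\frac{\zeta(u+v)}{\zeta(\ell)},\qquad v=\ell-r.\tag{3.1}$$
*Given these variables, $\mathcal R$ and $\mathcal C$ are independent. The remainder rooted at $x_2$ has law $\mathbb P_{u+v}$, and the law of $\mathcal C$ depends only on $(u,r)$.*

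*There are $b>0$ and a function $g$ such that, with $\bar g(u)=u^{p-2}e^{-bu}$,*
$$w(u,r)\le C\bar g(u)\zeta(r),\qquad \lim_{r\to\infty}r^{3/2}w(u,r)=g(u),\qquad\int_0^\infty g=\mathfrak a.\tag{3.2}$$
*Finally, for every $k\geq0$,*
$$\int_0^\infty\pi_\ell(u,r)\Big(1+\log^+\frac{\rho\wedge1}{u}\Big)^kdu\le C_k\big(\rho^{-2}+\rho^{-3/2}\big).\tag{3.3}$$

We prove the identity and the bounds first, and then compute $\int g$.

### 3.1 Welding two cells

For $W=2+\gamma^2$, the singularities in (Q3) vanish. Haar measure on the Möbius group factors as $\Lambda(de)\,dT$, where $e$ is the preimage of $(0,\infty)$ and $T$ parametrizes dilations. Comparing the two statements in (Q3) shows that $\mathcal M_2(2+\gamma^2)$ is a multiple of $\mathrm{QD}$ marked by a chord sampled from $\Lambda$.

Apply (Q4) with weights $(2,\gamma^2)$, and then with weights $(\gamma^2/2,\gamma^2/2)$ to the cut piece. Multiply by $e^{-\mu A+\ell}$, noting that areas add and that $\ell=(u+v)+(r-u)$. By (Q1), (Q2) and (Q5) we obtain (3.1) and the stated conditional laws, with
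$$w(u,r)=c_0\int_0^\infty k(u,t)k(t,r)\,dt,\qquad k(t,r)=e^{r-t}H(t,r).\tag{3.4}$$
Here $c_0>0$ is a constant. The same identity holds without weights, with the same $c_0$, if $k$ is replaced by $H_0$ and $\zeta(\ell)$ by $\ell^{-p-1}$.

Separation of variables gives, for $t<r$,
$$H(t,r)=\frac{2p^2}{\theta tr}\sum_{n\ge1}(-1)^{n+1}n^2I_{np}(t)K_{np}(r).$$
Each function $\sqrt r\,e^rK_{np}(r)$ decreases to $\sqrt{\pi/2}$. Hence $r^{3/2}k(t,r)$ converges as $r\to\infty$, and it is at most $Ct^{p-1}$ when $t\le1$ and $r\ge2$.

For $t\ge1$, compare the cone with the half-plane that contains it and is bounded by the line $e^{i\theta}\mathbb R$. The killed Poisson kernel of this half-plane is $yK_1(\varpi)/(\pi\varpi)$, where $y$ is the distance to the line and $\varpi$ is the distance to $re^{i\theta}$. Near $t$ we have
$$\varpi\ge c(t+r),\qquad \varpi\ge r-t\cos\theta-1 .$$
The boundary gradient estimate then gives $k(t,r)\le Ct\,(t+r)^{-3/2}e^{-t(1-\cos\theta)}$.

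Together with $H\le H_0$, these bounds show that $k(t,r)\le Ct^{p-1}e^{-bt}\zeta(r)$ for some $b>0$. Insert this for the second factor in (3.4). For the first factor, use $k(u,t)\le e^{t-u}H_0(u,t)$ when $t\le2$, and the bound just proved when $t\ge2$. Since $\int H_0(u,t)t^{p-1}dt=Cu^{p-2}$, we obtain the first bound in (3.2), after decreasing $b$. Dominated convergence gives the limit $g$.

We turn to (3.3). If $r\ge\ell/2$, then $\pi_\ell\le C\bar g(u)\zeta(u+v)$, and (3.3) follows by integration.

If $r\le\ell/2$, then $\pi_\ell\le Cw$. For $r\ge1$ use (3.2). For $r\le1$ use
$$w(u,r)\le C\int H_0(u,t)H_0(t,r)\,dt .$$
This kernel is homogeneous of degree $-3$. At $r=1$ it is $O(u^{p-2})$ near zero and integrable at infinity, which proves (3.3).

### 3.2 The two constants

The next two lemmas give $\int g=c_0/(\sqrt{2\pi}\sin\theta)=\mathfrak a$ and complete the proof of Proposition 3.1.

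**Lemma 3.2.** *We have $c_0=\theta\sin\theta/(1-\gamma^2/4)$.*

*Proof.* Use the unweighted disk of unit boundary length. Since $\int H_0(u,t)\,du=1/(\theta t)$, the unweighted form of (3.1) shows that the expected density of $\Lambda$ at time separation $r\to0$ is asymptotic to
$$c_0\int_0^\infty\frac{H_0(t,r)}{\theta t}\,dt=\frac{c_0}{\theta\sin\theta}\,r^{-2}.$$

Send three typical points to $0,1,\infty$, and restrict to the event that all three arcs have length at least $1/4$. For small $\delta$, let $x_\delta$ satisfy $\mathcal L[0,x_\delta]=\delta$. Then
$$\Lambda\big([x_\delta,1]\times(-\infty,0]\big)=\log(1/x_\delta).$$
Integrating the density, the conditional mean of this quantity is asymptotic to $\frac{c_0}{\theta\sin\theta}\log(1/\delta)$.

On the other hand, for the field $h$ of (Q2), the length of $[0,\varepsilon]$ is comparable in law to
$$\varepsilon^{1-\gamma^2/4}e^{\gamma B/2}L' .$$
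Here $B$ is centered Gaussian with variance $2\log(1/\varepsilon)$, and $L'$ has a fixed law with small positive moments. Therefore $\log x_\delta/\log\delta\to(1-\gamma^2/4)^{-1}$ in probability.

Markov's and Hölder's inequalities also give $\mathbb P(x_\delta<\varepsilon)\le C(\varepsilon^c/\delta)^c$. So the ratio is uniformly integrable, and the two asymptotics can be compared. $\square$

**Lemma 3.3.** *As $r\to\infty$, we have $r^{3/2}\iint k(u,t)k(t,r)\,du\,dt\to1/(\sqrt{2\pi}\sin\theta)$.*

*Proof.* Put $\mathcal Kf(r)=\int f(t)k(t,r)\,dt$ and $\phi_\nu(t)=e^tK_\nu(t)$. The function $K_\nu(|z|)\sin(\nu\arg z)$ solves $\Delta f=f$. For $|\Re\nu|<p$ it is the Poisson integral of its boundary values in the cone. Taking the normal derivative and using the symmetry of $H$ gives
$$\mathcal K\phi_\nu(r)=\frac{\nu}{\sin\nu\theta}\,\frac{\phi_\nu(r)}r .$$
We also have the Bessel identities
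$$1=\frac2\pi\int_0^\infty\phi_{i\tau}\,d\tau,\qquad \frac{\phi_{i\tau}(t)}t=\frac{\Im\,\phi_{1+i\tau}(t)}\tau .$$
Fubini's theorem applies because $|K_{i\tau}(t)|\le e^{-\delta\tau}K_0(t\cos\delta)$ for small $\delta>0$. Hence
$$\mathcal K^21(r)=\frac2{\pi r}\int_0^\infty\Im\Big[\frac{(1+i\tau)\,\phi_{1+i\tau}(r)}{\sin((1+i\tau)\theta)}\Big]\frac{d\tau}{\sinh\tau\theta}.$$
Now $\sqrt r\,\phi_\nu(r)\to\sqrt{\pi/2}$, boundedly for $\Re\nu$ in compact sets. By Cauchy's estimate, the imaginary part above is uniformly $O(\tau)$ near zero after multiplication by $\sqrt r$. So the required limit is
$$\sqrt{\frac2\pi}\;\frac1\theta\int_0^\infty\frac{\theta^{-1}\sin\theta\;y\coth y-\cos\theta}{\sin^2\theta+\sinh^2y}\,dy .$$
To evaluate it, use
$$\int_0^\infty\frac{dy}{\sin^2\theta+\sinh^2y}=\frac{\pi-2\theta}{\sin2\theta},\qquad\int_0^\infty\frac{y\coth y\,dy}{\sin^2\theta+\sinh^2y}=\frac{\theta(\pi-\theta)}{2\sin^2\theta}.$$
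The first formula is classical. For the second, integrate by parts to reach $\int\log(1+\sin^2\theta/\sinh^2y)\,dy$, whose derivative in $\theta$ is $\pi-2\theta$ by the first. The limit equals $\sqrt{2/\pi}/(2\sin\theta)$. $\square$

## 4 Tightness

In this section we bound $D$ by a weighted count of separating chords. For $x_1<x_2$, let $\chi(e)$ be the $D$-diameter of the hyperbolic ball of radius $5$ centered at $\frac{x_1+x_2}2+i\frac{|e|}2$. Define a pseudometric on $[0,\ell]$ by
$$X(s,t)=\int_{x_1<x_2}\mathbf 1\{e\text{ separates }x(s)\text{ from }x(t),\ \rho\ge1\}\,(1+\chi(e))\,\Lambda(de),$$
and put $\omega(\varepsilon)=\sup_{|t-s|\le\varepsilon\ell}X(s,t)$.

**Proposition 4.1.** *For $\ell\ge2$ there is a random variable $\Xi$ with $\mathbb E_\ell\,\Xi^8\le C\ell$ such that:*

1. *Any two points $x(s),x(t)$ are joined by a crosscut of $D$-diameter at most $C(X(s,t)+\Xi)$.*
2. *For every $n\ge2$, every point is within distance $C(\omega(1/n)+\Xi\log n)$ of the boundary.*
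3. *If $\varepsilon\ell\ge1$ and $\varepsilon\le1$, then $\|\omega(\varepsilon)\|_4\le C\varepsilon^{1/4}\sqrt\ell$.*

### 4.1 Moments of boxes

The following argument is an instance of Kac's moment method.

**Lemma 4.2.** *Let $I,J$ be deterministic time intervals whose gaps have length at least $G\in(0,1]$. For all $\ell$ and all integers $k\ge1$,*
$$\|\Lambda(I\times J)\|_k\le C_k\big(\sqrt{|I|}+\log(e/G)\big).$$

*Proof.* For $k=1$, integrate (3.3). We proceed by induction on $k$.

Write $M=\Lambda(I\times J)$. For $e\in I\times J$, call the gap contained in the kept arc the outer gap. Let $M(e)$ be the mass of the sub-box between $e$ and the outer gap. The normal form shows that when $M$ is large, the chords with $M(e)\ge M/3$ have mass at least $M/3$. Hence
$$M^k\le C_k\Big(M+\int_{I\times J}M(e)^{k-1}\Lambda(de)\Big).$$

Let $M'(e)$ be the mass of the same sub-box, computed in $\mathcal R$. Map $e$ to $(0,\infty)$ and the outer gap to $[-1,-y]$. Let $\psi$ uniformize $\mathcal R$ and fix $0,-1,\infty$. Then
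$$M(e)=-\log(1-y),\qquad M'(e)=-\log\big(\psi(-y)-\psi(-1)\big).$$
If $y\le1/2$, then $M(e)\le\log2$. Otherwise $M(e)\le M'(e)+\log\sup_{[-1,-1/2]}\psi'$.

The law of $\psi$ is fixed. So given the surface and $e$, we have $M(e)\le M'(e)+C$ with probability at least $1/2$. We may thus replace $M(e)$ by $M'(e)+C$ in expectation, at the cost of a factor $2$.

In $\mathcal R$ the gaps have length at least $\min(G,u)$. Apply Proposition 3.1, the induction hypothesis, and (3.3). $\square$

### 4.2 The cost of a chord

**Lemma 4.3.** *Let $\ell\ge2$.*

*(a) On $\{0<s<t<\ell,\ \rho\ge1\}$, the measure $\mathbb E_\ell[\chi^8\Lambda]$ has density at most $C\rho^{-3/2}$.*

*(b) The Palm integral of $\mathbf 1_{\{v\le1\}}\mathrm{diam}(\mathcal R)^8$ is at most $C\ell$.*

*Proof.* For (b), Proposition 3.1 gives the bound
$$C\ell\int_0^1\!\int_0^\infty\bar g(u)\,\zeta(u+v)\,\mathbb E_{u+v}[\mathrm{diam}^8]\,du\,dv .$$
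By Lemma 2.1 the integrand decays exponentially in $u$. Near the origin it is at most $Cu^{p-2}(u+v)^{a-p-1}$, which is integrable because $p>1$ and $a>1$.

For (a), let $B$ be the ball defining $\chi(e)$, and prune along $e$. Uniformize $\mathcal R$ by sending $x_1,x_2,o$ to three fixed points. By (S), with probability at least $c$ the ball $B$ lies in $\mathcal R$ and its image lies in a fixed compact set.

Now prune $\mathcal R$ along a chord whose kept arc is contained in $\Gamma$, and call the new remainder $\mathcal R'$. By (S) again, the second chords and curves for which $B\subset\mathcal R'$ have total mass at least $c$. On this event $\chi(e)\le\mathrm{diam}(\mathcal R')$. Therefore $\chi(e)^8$ is at most $C$ times the integral of $\mathrm{diam}(\mathcal R')^8$ over both prunings.

The first pruning has density at most $C\bar g(u)\rho^{-3/2}$. In the second, the kept length $v'$ is at most $u$, and the cut length is at least $v\ge1$. By (3.1) and (3.2), the second pruning contributes at most
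$$Cu(1+u)^{3/2}\int_0^u\!\int_0^\infty\bar g(u')\,\zeta(u'+v')\,\mathbb E_{u'+v'}[\mathrm{diam}^8]\,du'\,dv' .$$
By Lemma 2.1 this is at most $Ce^{bu/2}$, which is integrable against $\bar g$. $\square$

### 4.3 Proof of Proposition 4.1

For $x_0\in\mathbb R$ and $y>0$, let $B(x_0,y)$ be the hyperbolic ball of radius $3$ around $x_0+iy$. Let $E(x_0,y)$ be the set of chords with $x_0-x_1$ and $x_2-x_0$ in $[y,2y]$. Its $\Lambda$-mass is a positive constant, and each of its chords has $\chi(e)\ge\mathrm{diam}\,B(x_0,y)$. There are three cases.

* Suppose $\mathcal L[x_0-y,x_0+y]\le1$. Prune along the chords of $E(x_0,y/2)$, oriented so as to keep the arc containing $x_0$. By (S), the set $B(x_0,y)\cup[x_0,x_0+iy]$ lies in the remainder with probability at least $c$.
* Suppose $\mathcal L[x_0-2y,x_0+2y]\ge\ell-1$. Prune along $E(x_0,2y)$, keeping the arc containing $o$. The same conclusion holds for $B(x_0,y)\cup[x_0+iy,\infty]$.
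* Otherwise, every chord in $E(x_0,y)$ has $\rho\ge1$.

Let $\Xi$ be the supremum of the diameters of the sets in the first two cases and of the balls $B(x_0,y)$ in the third. Then $\Xi^8$ is bounded by a constant times
$$\int_{\rho\ge1}\chi^8\,d\Lambda+\int_{v\le1}\mathbb E_\Gamma\big[\mathrm{diam}(\mathcal R)^8\big]\,d\Lambda ,$$
where $\mathbb E_\Gamma$ averages over the curve. Lemma 4.3 gives $\mathbb E_\ell\,\Xi^8\le C\ell$.

For fixed $x_0$, the first case holds on an initial interval of heights and the second on a final interval. Cover the remaining heights by balls at dyadic heights. It follows that $[x_0,x_0+iy]$ has diameter at most $C\Xi$ plus $C$ times the integral of $\chi\mathbf 1_{\{\rho\ge1\}}$ over $\bigcup_{y'\le y}E(x_0,y')$.

*Claim 1.* Take the vertical segments above $x(s)$ and $x(t)$ up to height $|x(t)-x(s)|/2$, and join their tops horizontally. The chords used for the vertical segments separate the two points. The horizontal segment lies in a single ball $B(\cdot,\cdot)$.

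*Claim 2.* Given $x_0+iy$, divide $[x_0-y,x_0+y]$ into $n$ equal intervals. One of them has quantum length at most $\ell/n$. Let $x'$ be its center. We reach $x'+iy/(2n)$ through $O(\log n)$ balls. The chords needed to descend from there to $x'$ separate $x'$ from an endpoint of that interval.

*Claim 3.* Let $t-s\ge1$, and let $S$ be the set of chords counted by $X(s,t)$. It is covered by a bounded number of boxes with gaps at least $1/3$ and one side of length at most $t-s$. Hölder's inequality, Lemma 4.2 and Lemma 4.3(a) give
$$\mathbb E_\ell X(s,t)^4\le\mathbb E_\ell[\Lambda(S)^7]^{1/2}\;\mathbb E_\ell\Big[\int_S(1+\chi)^8d\Lambda\Big]^{1/2}\le C(t-s)^2 .$$
The same bound holds for the chords with $\rho\ge1$ that have an endpoint in a given unit interval. Dyadic chaining down to unit scale proves Claim 3. $\square$

## 5 Identification of the subsequential limits

In this section we prove the main theorems along subsequences, with a constant $\mathfrak d\in[0,\infty)$ that may depend on the subsequence.

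For a large parameter $N$, divide boundary lengths by $N$, and divide $\Lambda$, $X$ and $D$ by $\sqrt N$. Consider both the law $\mathbb P_N$ and the mixture $\sqrt N\,\zeta(\ell)\,d\ell\,\mathbb P_\ell$. We record the length, the boundary distances, and the measures $\Lambda$, $\chi\Lambda$, $\chi^2\Lambda$. After rescaling time to $[0,1]$, we use the uniform topology for functions and the vague topology away from the diagonal for measures.

By Section 4, every sequence $N\to\infty$ has a subsequence along which both laws converge. For the mixture, convergence is on compact ranges of the rescaled length $\sigma$. Write the limits as $\mathsf P_1$ and $\sigma^{-3/2}d\sigma\,\mathsf P_\sigma$. We keep the notation $\Lambda,D$ for the limiting objects.

### 5.1 The branching property

For a counterclockwise arc from $s$ to $t$, let $\Theta_{s,t}$ consist of its length, the restriction of $\Lambda$ to the open arc, and the function $D(s,\cdot)$ on the arc. All of these are shifted to start at $0$. Write $\Theta$ for the corresponding data of the whole boundary.

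**Proposition 5.1.** *(a) For $\sigma=1$ and for almost every $\sigma$, and all nonnegative $f,F$,*
$$\mathsf E_\sigma\!\int\Lambda(ds,dt)f(s)F(\Theta_{s,t})=\mathfrak a\int_0^\sigma\! f(s)\,ds\int_0^\sigma\Big(\frac\sigma{v(\sigma-v)}\Big)^{3/2}\mathsf E_v[F(\Theta)]\,dv .$$
*(b) Under $\sigma^{-5/2}d\sigma\,\mathsf P_\sigma\otimes\Lambda$, the law of $(\Theta_{s,t},\Theta_{t,s})$ is a product measure.*

*Proof.* It suffices to use bounded continuous test functions for which both arcs have rescaled length in a compact subset of $(0,\infty)$. By Lemma 4.2, the rescaled masses of the relevant boxes are bounded in $L^2$. So the Palm integrals converge to their limiting counterparts.

We show that, under the Palm measure, the data of the kept arc are close to the data of $\mathcal R$. We also show that the data of the cut arc are close to a function of $\mathcal C$.

*Lengths.* By (3.2), the length $u$ is tight before rescaling.

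*Distances.* Proposition 4.1 applied to $\mathcal R$ shows that the internal diameter of $\Gamma$ in $\mathcal R$ is $o(\sqrt N)$ in probability. Up to this error, distances from an endpoint of $\Gamma$ equal distances from $\Gamma$. The distance from a point to $\Gamma$ is determined by the piece containing that point.

*Boxes.* Fix a box compactly contained in one of the two arcs. By a partition of unity, we may assume that $e$ ranges over a small box $B_0$ and that the fixed box lies in a gap of $B_0$.

In the normal form of $B_0$, discard the chords with an endpoint of modulus outside $[3,e^T/3]$. Their mass is $O(1)$, which is negligible after rescaling. For every other chord, sending $e$ to $(0,\infty)$ maps each gap to an interval whose endpoints have bounded ratio.

The curve $\Gamma$ is independent of the surface, scale invariant in law, and disjoint from these intervals. Hence the uniformizing maps of $\mathcal R$ and $\mathcal C$ have tight distortion on them. The mass of the fixed box, a logarithm of a cross-ratio, therefore changes by a tight amount before rescaling.

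We can now apply Proposition 3.1. Change variables from $v$ to the length $u+v$ of $\mathcal R$, and integrate out $u$ using (3.2). This proves (a).

For (b), the lengths $(r,u,v)$ under $\ell^{-1}\zeta(\ell)\,d\ell\,\mathbb P_\ell\otimes\Lambda$ have density $w(u,r)\zeta(u+v)$. After the same change of variables, the integral of a product of test functions of $\mathcal R$ and $\mathcal C$ factorizes, up to a vanishing error. $\square$

### 5.2 The conformal structure

**Proposition 5.2.** *Under $\mathsf P_1$, and under $\mathsf P_\sigma$ for almost every $\sigma$, the measure $\Lambda$ has the law of $\mathfrak c\lambda$.*

*Proof.* If two boxes cross, one of them has mass at most $\log2$ before rescaling. So in the limit, crossing pairs of chords have zero $\Lambda\otimes\Lambda$-mass. By Proposition 4.1(3), no time is an endpoint for a set of chords of positive mass.

Thus the $k$-th moment measure of $\Lambda$ is carried by tuples of noncrossing chords with distinct endpoints. Such a tuple contains a chord with all the others on one side. Proposition 5.1(a) therefore expresses the $k$-th moment measure through the $(k-1)$-th moment measures at smaller lengths.

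By (2.2) and $\mathfrak a=\mathfrak c/\sqrt{8\pi}$, the moment measures of $\mathfrak c\lambda$ satisfy the same recursion. Hence all moments agree. They determine the law, because the $\lambda$-mass of a box is bounded by the diameter of the tree, which has Gaussian tails. $\square$

The $\lambda$-mass of a box is the tree distance between its gaps. So Proposition 5.2 and (2.1) give the convergence in Theorem 1.2, with the constant $\mathfrak c/\pi$.

### 5.3 The metric

**Proposition 5.3.** *There is a deterministic $\mathfrak d\in[0,\infty)$ such that $D$ is $\mathfrak d$ times the tree metric, under $\mathsf P_1$ and under almost every $\mathsf P_\sigma$.*

*Proof.* By Cauchy–Schwarz and the tightness of $\chi^2\Lambda$, the limit of $\chi\Lambda$ is absolutely continuous with respect to $\Lambda$. Chords with rescaled $\rho\le\varepsilon$ contribute at most $C\omega(\varepsilon/\sigma)$ to $X$, uniformly in its arguments.

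Consequently $X$ converges uniformly to the integral, along tree geodesics, of a locally integrable function. By Proposition 4.1(1), $D$ is bounded by a multiple of this limit. In particular, $D$ descends to the tree and is absolutely continuous along geodesics.

If $s,t$ represent the same point of the tree, their crosscut has vanishing rescaled diameter. Every path between the two sides meets this crosscut. So $D$ is additive along tree geodesics, and it is the integral of a density $\varrho$ against tree length.

By Lebesgue's differentiation theorem, at almost every chord $(s,t)$ we can compute $\varrho$ as a one-sided derivative from either side. It is therefore both a function of $\Theta_{s,t}$ and a function of $\Theta_{t,s}$. Proposition 5.1(b) forces both functions to equal one constant $\mathfrak d$.

Under $\mathsf P_1\otimes\Lambda$, Proposition 5.1(a) shows that the law of $\Theta_{s,t}$ is absolutely continuous with respect to its law in the mixture. Hence $\varrho=\mathfrak d$ there as well. $\square$

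## 6 The metric constant

In this section we show that the constants in Proposition 5.3 are positive and all equal, and we finish the proofs. We compare different scales by adding crossing distances along a branch.

Call a chord over $x_0$, together with its curve, *$R$-regular* if
$$\Gamma\subset\{z:\ |e|/R\le|z-x_0|\le R|e|\}.$$
Either arc may be the cut arc. By the product form of $\Lambda$, the irregular pairs with $\log|e|$ in a given interval have mass $\varepsilon_R$ times the length of that interval. Here $\varepsilon_R\to0$ as $R\to\infty$.

Consider a rooted disk with a marked arc $e_1$ of quantum length $u$, at a deterministic time position. Let $Y_T$ be the $D$-distance from $e_1$ to the concentric semicircle of radius $e^T|e_1|$. Define
$$q(u,T,y)=\liminf\ \mathbb P_\ell(Y_T\ge y),$$
where the lower limit is taken as $\ell$ and the quantum distance from $e_1$ to the root tend to infinity.

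**Lemma 6.1.** *Every subsequential constant $\mathfrak d'$ satisfies, for all $T,y,R$,*
$$\frac{\mathfrak d'}{\mathfrak c}\ge\frac y{T+C_R}\Big(\frac1{\mathfrak a}\int_0^\infty g(u)\,q(u,T,y)\,du-C\varepsilon_R\Big).$$

*Proof.* Let $x_0=x(\ell/2)$. Prune along chords over $x_0$, keeping the root. Compute $Y_T$ in the remainder, with $\Gamma$ as the marked arc.

For a regular pair, the hydrodynamically normalized uniformizing map moves points by $O(R|e|)$. So the region between $\Gamma$ and the semicircle defining $Y_T$ lies in
$$\{z:\ |e|/R\le|z-x_0|\le CRe^T|e|\}.$$
Each point belongs to this set for chords of total mass at most $T+C_R$. Every path from $x_0$ to $o$ crosses each of the regions. Hence
$$(T+C_R)\,D(x_0,o)\ge\int\mathbb E_\Gamma\big[Y_T\mathbf 1_{\rm regular}\big]\,d\Lambda.\tag{6.1}$$

Restrict to chords whose endpoints are at quantum distance at least $\delta\ell$ from both $x_0$ and $o$. Their values of $\log|e|$ lie in an interval of expected length $O(\sqrt\ell)$. Indeed, at every scale in this interval, apart from bounded end portions, a fixed fraction of the chords over $x_0$ have $\rho\ge1$, and (3.3) applies. So the irregular pairs have expected mass at most $C\varepsilon_R\sqrt\ell$.

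As $\ell\to\infty$ and then $\delta\to0$, the expected mass of the restricted chords divided by $\sqrt\ell$ tends to $\mathfrak c\,\mathbf E[\mathbf e(1/2)]$. The law of $u$ tends to $g/\mathfrak a$.

By Propositions 4.1 and 5.3, $\mathbb E_\ell D(x_0,o)/\sqrt\ell\to\mathfrak d'\,\mathbf E[\mathbf e(1/2)]$ along the subsequence. Take expectations in (6.1), and apply Proposition 3.1 and Fatou's lemma. $\square$

To bound $q$, we prune once more, this time removing the root. Let $\mathsf m_u$ be the measure
$$g(u')\,\zeta(u+u'+v_1+v_2)\,du'\,dv_1\,dv_2\ \mathbb P_{u+u'+v_1+v_2}$$
on disks with four consecutive arcs of lengths $u,v_1,u',v_2$. For such a disk, let $Y$ be the distance between the arcs of lengths $u$ and $u'$, and let $\mathsf h$ be $\pi$ times their effective resistance.

**Lemma 6.2.** *For $0\le T_1<T_2$ and $M\ge1$,*
$$(T_2-T_1+2C_R)\,q(u,T_2+2C_R,y)\ \ge\ \mathsf m_u\big[v_1+v_2\le M,\ \mathsf h\in[T_1,T_2],\ Y\ge y\big]-C_u\varepsilon_R\sqrt M .$$

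*Proof.* Prune along chords $e$ enclosing $e_1$, keeping $e_1$. Let $v_1,v_2$ be the quantum distances from $e_1$ to the endpoints of $e$. By Proposition 3.1, the Palm law of the remainder converges in total variation to $\mathsf m_u$ on $\{v_1+v_2\le M\}$.

Define regularity using the center of $e_1$. The chords with $v_1+v_2\le M$ occupy an interval of logarithmic scales. At every scale in this interval, apart from bounded end portions, a fixed fraction of the chords enclose $e_1$ and have an endpoint within quantum distance $M$ of it. By Lemma 4.2, the interval has expected length at most $C_u\sqrt M$. This bounds the mass of the irregular pairs.

For a regular pair, monotonicity of extremal distance gives
$$\big|\mathsf h-\log(|e|/|e_1|)\big|\le C_R .$$
So regular pairs with $\mathsf h\in[T_1,T_2]$ have mass at most $T_2-T_1+2C_R$. For each such pair, $\Gamma$ lies inside the semicircle of radius $e^{T_2+2C_R}|e_1|$, after increasing $C_R$ if necessary. Hence $Y_{T_2+2C_R}\ge Y$. Taking expectations proves the lemma. $\square$

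**Proposition 6.3.** *All subsequential constants are equal and positive.*

*Proof.* *Positivity.* By (Q6), we have $Y>0$ and $\mathsf h<\infty$ almost everywhere under $\mathsf m_u$. In Lemma 6.2, take $M=1$ and $T_1=0$. Take $T_2$ large and $y$ small, and then $R$ large.

For each $u$, this gives $q(u,T,y)>0$ for some $T,y$. Since $q$ increases with $T$ and decreases with $y$, there is one pair $T,y$ with $\int g\,q>0$. Lemma 6.1 with large $R$ gives $\mathfrak d'>0$.

*Equality.* Let $\mathfrak d$ be the constant along a subsequence $N_j$, and put $T=\sqrt{N_j}$. Fix $u$, and use $\mathsf m_u$ with $v_1+v_2$ near $\sigma T^2$. By Propositions 5.2 and 5.3, in the sense of convergence of the mixture over $\sigma$,
$$T^{-1}(\mathsf h,Y)\longrightarrow(\mathfrak c,\mathfrak d)\,\sqrt\sigma\;\mathbf e(U),$$
where $U$ is uniform on $[0,1]$. Here (3.3) shows that short chords do not contribute to $\mathsf h/T$. Proposition 4.1 shows that the two short arcs have negligible diameter.

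The variable $\mathbf e(U)$ has density $4xe^{-2x^2}$. Therefore
$$\mathfrak a\int_0^\infty\sigma^{-1/2}\,\mathbf P\big(\mathfrak c\sqrt\sigma\,\mathbf e(U)\in dt\big)\,d\sigma=dt .$$

Apply Lemma 6.2 with
$$[T_1,T_2]=[(1-\delta)T,\,T],\qquad y=(1-2\delta)\,\mathfrak d\,T/\mathfrak c,\qquad M=M_0T^2 .$$
By the preceding identity, the $\mathsf m_u$-term divided by $T$ is asymptotically as close to $\delta$ as we wish when $M_0$ is large. Choose $R$ after $M_0$, so that the error term is also small. We obtain
$$q\big(u,\ (1+\delta)T,\ (1-2\delta)\mathfrak d\,T/\mathfrak c\big)\to1\qquad\text{as }j\to\infty .$$

Lemma 6.1 now gives $\mathfrak d'\ge\mathfrak d\,(1-2\delta)/(1+\delta)$ for every other subsequential constant $\mathfrak d'$. Let $\delta\to0$ and exchange the roles of the two constants. $\square$

*Proof of Theorems 1.1 and 1.2.* Propositions 5.2, 5.3 and 6.3 show that the boundary distances and $\Lambda$ converge jointly along the full family $\ell\to\infty$. This proves Theorem 1.2 and the last assertion of Theorem 1.1. By Proposition 4.1(2), every point is within $o(\sqrt\ell)$ of the boundary, in probability. So the spaces converge in the Gromov–Hausdorff topology.

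It remains to identify the area measure. Push $\mathcal A/A$ to a nearest boundary point, and let $\nu$ be a joint subsequential limit on $\mathcal T$.

Under the Palm measure, (Q1) shows that $\mathcal R$ carries the fraction $v/\ell+o(1)$ of the area. Every point of $\mathcal R$ is within $o(\sqrt\ell)$ of the kept arc, since a short path to the boundary either ends on that arc or meets $\Gamma$.

Hence, at length-almost every point of $\mathcal T$, each of the two closed subtrees on either side has $\nu$-mass at least its $\mathbf m$-mass. These subtrees overlap only at that point, and $\nu$ has at most countably many atoms. So equality holds almost everywhere. Such subtrees determine a probability measure on $\mathcal T$, and therefore $\nu=\mathbf m$. $\square$
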